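# Global solutions for three-dimensional gravity water waves over a variable bottom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and scattering for small, smooth, localized solutions of the three-dimensional gravity water wave equations over a non-flat bottom. The bottom is a smooth, compactly supported perturbation of a flat one, and it need not be small. We assume that the linearized problem has no trapped modes, and we prove that this holds for an open dense set of bottoms.

## 1. Introduction

Let $b\in C_c^\infty(\mathbb R^2)$ with $\max b<1$. An ideal irrotational fluid fills $\{-1+b(x)<y<\eta(t,x)\}$. Its potential $\phi$ is harmonic, satisfies the Neumann condition on the bottom, and equals $\psi$ on the surface. With $G(\eta,b)\psi=(\phi_y-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}$, the equations are
$$
\eta_t=G(\eta,b)\psi,\qquad 
\psi_t=-\eta-\frac{|\nabla\psi|^2}2+\frac{(G(\eta,b)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}. \tag{1.1}
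$$
A *trapped mode* is an $L^2$ eigenfunction of $G(0,b)$. It gives a time-periodic solution of the linearized equations, so it obstructs even linear decay. Put
$$
\omega=\sqrt{|D|\tanh|D|},\qquad u=\eta+i\omega\psi,\qquad U=(\eta,\nabla\psi).
$$

**Theorem 1.** There is an integer $n_0$ with the following property. If $b$ has no trapped modes, there are $\varepsilon_0,C>0$ such that all Schwartz data with
$$\varepsilon:=\|\langle x\rangle^{n_0}(\eta_0,\psi_0)\|_{H^{n_0}}\le\varepsilon_0$$
generate a unique global smooth solution of (1.1). For $t\ge0$ and $T\ge1$,
$$
\|u(t)\|_{H^{20}}+\langle t\rangle^{2/9}\|U(t)\|_{\infty}+\int_0^\infty\|\langle x\rangle^{-2}U\|_{H^{20}}\,ds\le C\varepsilon,
$$
$$
\Big(\frac1T\int_T^{2T}\|\nabla U\|_{W^{15,\infty}}^2\,ds\Big)^{1/2}\le \frac{C\varepsilon}{T}.
$$
Moreover, $e^{it\omega}u(t)$ converges in $H^{20}$ as $t\to\infty$.

**Theorem 2.** For every $b$ as above, the bottom $sb$ has no trapped modes for all but finitely many $s\in[0,1]$. Among bottoms supported in a fixed ball, those without trapped modes form a $C^1$-open, $C^\infty$-dense set containing $0$.

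Thus Theorem 1 applies to all small bumps and to generic large ones. We do not decide whether exceptional bottoms exist.

### Previous results

In infinite depth, small-data global existence for 3D gravity waves is due to Wu [Wu] and Germain–Masmoudi–Shatah [GMS1]. Zheng [Z] weakened the localization assumption, and Ifrim–Pineau–Tataru [IPT] recently removed it, at low regularity. In finite depth, Wang [Wa1] proved global existence and scattering over a **flat** bottom.

For variable bottoms, the known results are local well-posedness [L, ABZ] and existence on long finite time intervals [AL, FM]. To my knowledge, Theorem 1 is the first global existence theorem for water waves over a non-flat bottom, even for arbitrarily small $b\neq0$.

### Method

We transfer the central idea of [Wu]: the gravity wave nonlinearity is *cubic in nature*. As there, this keeps a lower-order norm bounded. A generalized Sobolev inequality converts that bound into decay at the rate $1/t$, and the top-order energy then grows only like $t^{C\varepsilon}$.

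The bottom destroys the scaling field and the exact Clifford identities used in [Wu]. It also adds a large linear term, and in finite depth the three-wave phase degenerates to third order at low frequency. We deal with these difficulties as follows.

* We prove a version of Wu's Sobolev inequality without scaling (§2). It uses one rotation and a weight $\langle x\rangle^{1/2+}$, a combination that appears for capillary waves in [GMS2].
* The same weight gives time-integrable local decay. We propagate this through the bottom by solving a Volterra equation (§3). Using local decay to handle an obstacle follows the philosophy of [KSS].
* We expose the cubic structure by averaging in time (§6). This version of Shatah's normal form [Sh] is modeled on the modulation decompositions used for KP-II [HHK].

The lower bound on the phase, and the observation that the energy estimate needs sharp decay only for $\nabla U$, are due to Wang [Wa1, Wa2] when $b=0$.

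### Quoted facts and notation

We use the following local theory [ABZ, dP]. Data in $H^\infty$ whose depth and Taylor coefficient have positive lower bounds generate a unique maximal $H^\infty$ solution. It continues as long as such lower bounds persist and $\|(\eta,\psi)\|_{H^{10}}$ stays bounded. We also use standard elliptic regularity, Moser estimates, and the boundedness of Mikhlin multipliers on $L^2(\langle x/T\rangle^{2a}dx)$ for $|a|<1$, uniformly in $T$.

As a function of $\lambda=|\xi|$, $\omega$ satisfies
$$4\omega^3\omega''=-(\tanh\lambda-\lambda\operatorname{sech}^2\lambda)^2-4\lambda^2\tanh^2\lambda\operatorname{sech}^2\lambda.$$
With the expansions at $0$ and $\infty$, this gives
$$
\omega'(\lambda)\approx\langle\lambda\rangle^{-1/2},\qquad -\omega''(\lambda)\approx\lambda\langle\lambda\rangle^{-5/2}. \tag{1.2}
$$

The numbers $N>0$ and $R,S,T\ge1$ are dyadic. $P_N$ is a Littlewood–Paley projection; all estimates for it also hold for similar multipliers adapted to $|\xi|\approx N$. We work on a time interval $[0,T_*]$, with constants independent of $T_*$. Set
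$$I_T=\{t\in[0,T_*]:T/8\le1+t\le8T\},\qquad L^pE=L^p(I_T;E).$$

Let $\Omega=x_1\partial_2-x_2\partial_1$ and $\Omega^{\le1}f=(f,\Omega f)$. In polar coordinates $(r,\theta)$, define
$$
\|f\|_{\mathcal Z}=\|\Omega^{\le1}f\|_{L^\infty_rL^2_\theta},\qquad 
\|f\|_{\mathcal H}=\|f\|_{\mathcal H_T}=\|\langle x/T\rangle^{2/3}\Omega^{\le1}f\|_2 .
$$
Since $H^1(S^1)$ is an algebra, $\mathcal Z\subset L^\infty$ is an algebra and $\|fg\|_{\mathcal H}\lesssim\|f\|_{\mathcal H}\|g\|_{\mathcal Z}$. By Minkowski's inequality, convolution kernels with an integrable radial majorant act boundedly on $L^\infty_rL^2_\theta$. In particular, $P_N$ is bounded on $\mathcal Z$. Finally,
$$
e^{it\omega}xe^{-it\omega}=x+t(\nabla_\xi\omega)(D). \tag{1.3}
$$
By interpolation, $e^{it\omega}$ is therefore bounded on $\mathcal H_T$ for $|t|\lesssim T$.

## 2. The free flow

In this section $w=e^{-it\omega}P_Nf$ and $\|f\|_2=1$.

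**Lemma 3.** For any time interval $I$,
$$\|w\|_{L^2(I;L^\infty_rL^2_\theta)}\lesssim N^{1/2}\langle N\rangle\log(2+|I|).$$

*Proof.* Split $\hat f$ into four sectors, in each of which some $|\partial_{\xi_j}\omega|\gtrsim\langle N\rangle^{-1/2}$. Fix $x_j$ and apply Plancherel in the other two variables. Together with conservation of the $L^2$ norm, this gives, for any $r_0>0$,
$$\|w\|^2_{L^2(I\times\{|x|\le r_0\})}\lesssim\min(r_0\langle N\rangle^{1/2},|I|).$$
The same bound holds for $N^{-j}\nabla^jw$.

For $r_0\ge1/N$, the one-dimensional Sobolev inequality gives
$$
\sup_{r\approx r_0}\|w\|_{L^2_\theta}^2\lesssim r_0^{-1}\int_{|x|\approx r_0}\big(N|w|^2+N^{-1}|\nabla w|^2\big)dx.
$$
The time integral is $\lesssim N\min(\langle N\rangle^{1/2},|I|/r_0)$. Sum this over dyadic $r_0$. The ball $|x|\le1/N$ contributes $O(N\langle N\rangle^{1/2})$, by the rescaled embedding $H^2\subset L^\infty$. ∎

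**Lemma 4 (generalized Sobolev inequality).** Suppose $f$ is supported in $|x|\le R$ and $t\ge C_0R\langle N\rangle^{1/2}$, with $C_0$ large. Then
$$
|w(t,x)|\lesssim\langle N\rangle^CN^2\langle Nt\rangle^{-3}R\quad\text{for }|x|\le t/(C_0\langle N\rangle^{1/2}), \tag{2.1}
$$
$$
\|w(t)\|_{L^\infty_rL^2_\theta}\lesssim\langle N\rangle^Ct^{-1}(R/N)^{1/2}. \tag{2.2}
$$

*Proof.* Estimate (2.1) follows from nonstationary phase and $\|f\|_1\lesssim R$. If $Nt\le1$, it holds for all $x$. Since $R\le t$, it implies (2.2) wherever it holds. So assume $Nt\ge1$, and consider $r\ge t/(C_0\langle N\rangle^{1/2})$. We suppress powers of $\langle N\rangle$.

Put $R'=\max(R,1/N)\le t$ and $a=\min(1,NR)$. Consider the self-adjoint operators $\mathsf X=|x|^2/t^2$ and $\mathsf Y=\omega'(|D|)^2$. The symbol of $\mathsf Y$ has gradient $O(|\xi|)$ and bounded Hessian. Hence
$$\||x|^je^{is\mathsf Y}P_Nf\|_2\lesssim R'^j(1+|s|N^2)^ja,\qquad j\le2.$$
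By (1.3),
$$
\|(\mathsf X-\mathsf Y)e^{is\mathsf Y}w\|_2\lesssim t^{-1}R'(1+|s|N^2)^2a.
$$

By (1.2), there is a real $\Xi\in C_c^\infty$ with $\Xi(\omega'(\lambda)^2)=\lambda\omega'(\lambda)$ for $\lambda\approx N$. For $N\le1$ we can take $\Xi(y)=N\Xi_N((1-y)/N^2)$, with $\Xi_N$ bounded in $C_c^\infty$. For $N\geq 1$ the seminorms of $\Xi$ grow polynomially. Thus
$$\int|\hat\Xi(s)||s|(1+|s|N^2)^2ds\lesssim N^{-1}.$$
The identity
$$e^{is\mathsf X}-e^{is\mathsf Y}=i\int_0^se^{i(s-s')\mathsf X}(\mathsf X-\mathsf Y)e^{is'\mathsf Y}ds'$$
now gives $\|(\Xi(\mathsf X)-\Xi(\mathsf Y))w\|_2\lesssim R'a/(tN)$. Also $\|x\cdot\nabla w-it\Xi(\mathsf Y)w\|_2\lesssim NR'a$, by (1.3). Therefore
$$\|(x\cdot\nabla-it\Xi(\mathsf X))w\|_2\lesssim R'a/N.$$

Since $\Xi(\mathsf X)$ is a real function of $x$,
$$r\partial_r|w|^2=2\operatorname{Re}\big[\bar w\,(x\cdot\nabla-it\Xi(\mathsf X))w\big].$$
Integrating $\partial_r(r^2|w|^2)$ gives
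$$\sup_r r^2\|w\|^2_{L^2_\theta}\lesssim a^2(1+R'/N)\lesssim R/N.$$
This proves (2.2). ∎

For any complex function $u$, put $U=(\operatorname{Re}u,\nabla\omega^{-1}\operatorname{Im}u)$ and $\ell(t)=\|\langle x\rangle^{-2}U(t)\|_{H^{20}}$. Define
$$
\|u\|_{X^\gamma}=\sup_t\|u\|_{H^{20}}+\sup_{T,N}(NT)^{1/2}\langle N\rangle^{20}\|P_Nu\|_{L^2\mathcal Z}+\sup_TT^\gamma\|\ell\|_{L^2(I_T)},
$$
$$
\|f\|_{Y^\gamma}=\|\langle x\rangle^\gamma\Omega^{\le1}\langle D\rangle^Kf\|_2,
$$
where $K$ is a sufficiently large absolute integer.

**Proposition 5.** If $\frac12<\gamma<\gamma'\le\frac23$, then $\|e^{-it\omega}f\|_{X^\gamma}\lesssim\|f\|_{Y^{\gamma'}}$.

*Proof.* Rotations, derivatives and Riesz transforms commute with the flow. After applying them, decompose the data into dyadic spatial shells. It suffices to prove, for $\|f\|_2=1$ with support in $|x|\le R$,
$$
(NT)^{1/2}\|w\|_{L^2L^\infty_rL^2_\theta}\lesssim\langle N\rangle^CR^{1/2}\log(2R),
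$$
$$
T^\gamma\sum_N\langle N\rangle^{-C}\|\langle x\rangle^{-2}w\|_{L^2L^2}\lesssim R^\gamma\log (2R).
$$
Frequencies with $T\le16C_0R\langle N\rangle^{1/2}$ are covered in both bounds by Lemma 3.

For the other frequencies, the first bound follows from (2.2). In the second sum, the region in (2.1) contributes
$$\lesssim T^{\gamma+1/2}R\sum_NN^2\langle NT\rangle^{-3}\lesssim T^{\gamma-3/2}R\lesssim R^\gamma.$$
Its complement contributes $\lesssim T^{\gamma-3/2}\log(2R)$, because $\|w\|_2\lesssim\min(1,NR)$. ∎

## 3. The bottom

### Flattening

Let $\Sigma=\mathbb R^2\times(-1,0)$. For small $h>0$, choose a smooth $\chi_b(z)$ supported in $z\le-2h$, with $\chi_b(-1)=1$ and $1+\chi_b'b>0$. This is possible because $\max b<1$. Choose $\chi_\eta(z)$ supported in $z\ge-h$ with $\chi_\eta(0)=1$. We use the coordinates
$$y=\rho(t,x,z)=z+\chi_b(z)b(x)+\chi_\eta(z)\eta(t,x).$$
Laplace's equation becomes $\operatorname{div}_{x,z}(\Lambda\nabla_{x,z}\phi)=0$, where
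$$
\Lambda=\begin{pmatrix}\rho_zI&-\nabla_x\rho\\-\nabla_x\rho^{\mathsf T}&(1+|\nabla_x\rho|^2)/\rho_z\end{pmatrix}=I+p_b+p_\eta .
$$
Here $p_b$ is independent of $\eta$ and supported in a compact set $\Sigma_b=\{|x|\le R_0,\ -1\le z\le-2h\}$. The matrix $p_\eta$ is a smooth function of $(z,\eta,\nabla\eta)$, independent of $b$, which vanishes when $(\eta,\nabla\eta)=0$. We always assume that $\|\eta\|_{W^{1,\infty}}$ is small.

For a vector field $f$ on $\Sigma$, let $\mathcal Rf=\nabla_{x,z} w$, where $w|_{z=0}=0$ and
$$\int_\Sigma\Lambda\nabla w\cdot\nabla w'=-\int_\Sigma f\cdot\nabla w'$$
for all $w'$ vanishing at $z=0$. Then
$$
\nabla_{x,z}\phi=(1+\mathcal R\Lambda)(\nabla\psi,0),\qquad G(\eta,b)\psi=-\operatorname{div}_x\int_{-1}^0(\Lambda\nabla_{x,z}\phi)_x\,dz, \tag{3.1}
$$
where $(\cdot)_x$ is the horizontal part.

There is $\kappa>0$ such that, for weights $W(x)$ with $|\nabla W|\le\kappa W$ and $|\partial^\alpha W|\lesssim W$,
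$$
\|W\mathcal Rf\|_{H^j}\lesssim\|Wf\|_{H^j},\qquad \|\mathcal Rf\|_{W^{j,\infty}}\lesssim\|f\|_{W^{j+2,\infty}}, \tag{3.2}
$$
provided $\|\eta\|_{W^{j+3,\infty}}\lesssim1$. To see this for $j=0$, test with $W^2w$ and use $\|Ww\|_2\le\|Ww_z\|_2$. Local elliptic regularity on unit cylinders gives higher $j$. Taking $W=e^{-\kappa\langle x-x_0\rangle}$ and using Sobolev embedding gives the second estimate. All polynomial weights below are comparable to weights of this kind.

We write $\phi^b,\mathcal R_b$ when $\eta$ is replaced by $0$, and $\phi^\eta,\mathcal R_\eta$ when $b$ is replaced by $0$. We write $\phi^0,\mathcal R_0$ when both are. For two coefficient matrices and the same $\psi$, subtracting the weak formulations gives
$$
\mathcal R'-\mathcal R=\mathcal R'(\Lambda'-\Lambda)\mathcal R,\qquad \nabla(\phi'-\phi)=\mathcal R'(\Lambda'-\Lambda)\nabla\phi=\mathcal R(\Lambda'-\Lambda)\nabla\phi'. \tag{3.3}
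$$

### The linear operator

We have $\phi^0=\frac{\cosh((1+z)|D|)}{\cosh|D|}\psi$. Define
$$A\psi=\nabla_{x,z}\phi^0|_{\Sigma_b},\qquad M=p_b+p_b\mathcal R_bp_b.$$
The operator $M$ is real, bounded and self-adjoint on $L^2(\Sigma_b)$. Pairing $(I+p_b)\nabla\phi^b$ with the gradient of a flat harmonic extension, and using (3.3), gives
$$
G(0,b)=\omega^2+A^*MA. \tag{3.4}
$$
The Dirichlet principle gives $G(0,b)\ge c\,\omega^2$ with $c>0$.

The operator $A$ is $\nabla$ followed by a multiplier whose symbol is real analytic and Schwartz, uniformly for $z\le-2h$. Hence $\|A\psi\|\lesssim\|\langle x\rangle^{-2}\nabla\psi\|_2$. Also, $A^*g$ is the divergence of a Schwartz field with seminorms $O(\|g\|)$.

Let $k(t)=A\omega^{-1}\sin(t\omega)A^*$, a compact operator. By nonstationary phase, frequency $N$ contributes $O(N^3\langle N\rangle^{-10}\langle Nt\rangle^{-4})$ to its norm. So $\|k(t)\|\lesssim\langle t\rangle^{-3}$. Consequently
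$$
\mathcal K(\tau)=\int_0^\infty e^{i\tau t}k(t)\,dt
$$
is bounded and Lipschitz on $\operatorname{Im}\tau\ge0$ and tends to zero at infinity. For $\operatorname{Im}\tau>0$ it equals $A(\omega^2-\tau^2)^{-1}A^*$.

**Lemma 6.** For $\operatorname{Im}\tau\ge0$, the operator $1+\mathcal K(\tau)M$ fails to be invertible exactly when $\tau$ is real and nonzero and $\tau^2$ is an eigenvalue of $G(0,b)$.

*Proof.* For $\tau=0$, the operator $\tilde A=A\omega^{-1}$ is bounded and $1+\tilde A^*M\tilde A\ge c$. Hence $1+\tilde A\tilde A^*M$ is invertible.

For $\tau\ne0$ we use the Fredholm alternative. Suppose $0\neq g=-\mathcal K(\tau)Mg$. Set $f=A^*Mg$ and $\psi=-(\omega^2-\tau^2)^{-1}f$.

If $\operatorname{Im}\tau>0$, then $A\psi=g$ and $G(0,b)\psi=\tau^2\psi$. This contradicts $G(0,b)\ge0$.

If $\tau$ is real, we use Agmon's argument [Ag]. We have $\operatorname{Im}\langle\mathcal KMg,Mg\rangle=-\operatorname{Im}\langle g,Mg\rangle=0$. By the Plemelj formula, $\hat f$ vanishes on the circle $\omega=|\tau|$. So $\psi\in H^\infty$, $A\psi=g$, and $\psi$ is an eigenfunction.

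Conversely, let $\psi$ be an eigenfunction. Then $g=A\psi\neq0$, since $\omega^2$ has no eigenvalues. Apply $A(\omega^2-(\tau+i0)^2)^{-1}$ to $(\omega^2-\tau^2)\psi=-A^*Mg$. This gives $g=-\mathcal K(\tau)Mg$. ∎

**Proof of Theorem 2.** Zero is never an eigenvalue, since $G(0,b)\ge c\,\omega^2$. The operator $M$ depends continuously on $b\in C^1$ and vanishes for $b=0$. Openness follows from Lemma 6 and the decay of $\mathcal K$. It remains to prove the finiteness assertion, which implies density.

The operator $M_s$ associated with $sb$ is analytic in $s$ on an open interval $\mathcal J\supset[0,1]$. In polar coordinates,
$$\mathcal K(\tau)=\int_0^\infty \frac{E(\lambda)}{\omega(\lambda)^2-\tau^2}\,d\lambda,$$
where $E$ is real analytic with Hilbert–Schmidt values. By deforming the contour, $\mathcal K$ continues analytically across $(0,\infty)$.

Let $\mathcal B\subset\mathcal J\times(0,\infty)$ be the set where $1+\mathcal K(\tau)M_s$ is not invertible. It is compact over compact subsets of $\mathcal J$, by invertibility at $\tau=0$ and for large $\tau$.

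Near $(s_0,\tau_0)\in\mathcal B$, Lyapunov–Schmidt reduction describes non-invertibility by a scalar holomorphic equation $\Delta(s,\tau)=0$. By Lemma 6 it has no roots with $s$ real and $\operatorname{Im}\tau>0$. In particular $\Delta(s_0,\cdot)\not\equiv0$, so the roots form finitely many Puiseux branches.

Suppose $(s_0,\tau_0)$ is not isolated in $\mathcal B$. Then some branch
$$\tau=\tau_0+\sum_{j\ge1} c_j\sigma^{j/p},\qquad\sigma=\pm(s-s_0)>0,$$
is real along a sequence $\sigma\to0$. So all $c_j$ are real. If a non-integer power occurs, take the first one and continue $\sigma$ to $e^{\pm i\pi}\sigma$. For one of the two signs this produces a root with $s$ real and $\operatorname{Im}\tau>0$, which is impossible. The branch is therefore a real analytic graph over a full neighborhood of $s_0$.

It follows that the non-isolated points of $\mathcal B$ project onto an open and closed subset of $\mathcal J$. This subset omits $0$, so it is empty. Thus $\mathcal B$ is discrete, and hence finite over $[0,1]$. ∎

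From now on, $b$ has no trapped modes.

**Proposition 7.** Let $\frac12<\gamma<\gamma'\le\frac23$. Suppose that
$$
u(t)=u^\flat(t)+\int_0^te^{-i(t-s)\omega}A^*Mg(s)\,ds,\qquad g=A\omega^{-1}\operatorname{Im}u.
$$
Then $\|u\|_{X^\gamma}\lesssim\|u^\flat\|_{X^{\gamma'}}$. If $T_*=\infty$ and the right side is finite, then $e^{it\omega}(u-u^\flat)$ converges in $H^{20}$.

*Proof.* Normalize $\|u^\flat\|_{X^{\gamma'}}=1$ and choose $\gamma<\gamma_1<\gamma_2<\gamma'$. Let $g_0=A\omega^{-1}\operatorname{Im}u^\flat$, extended by zero. Then $\|\langle t\rangle^{\gamma_2}g_0\|_{L^2}\lesssim1$, and on $[0,T_*]$,
$$g+k*Mg=g_0.$$
By Lemma 6, $(1+\mathcal KM)^{-1}$ is bounded and Lipschitz on the closed upper half-plane and analytic inside. It is therefore a multiplier on $H^{\gamma_2}(\mathbb R_\tau)$, and it produces the unique solution of this Volterra equation. Hence $\|\langle t\rangle^{\gamma_2}g\|_{L^2}\lesssim1$.

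Let $J_S=\{S\le1+s<2S\}$, and let $J\subset J_S$ be an interval. Lemma 3 gives
$$\|\langle x\rangle^{-2}e^{-it\omega}\langle D\rangle^{-2}f\|_{L^2(J;L^2)}\lesssim\log(2S)\|f\|_2.$$
By duality and (1.3),
$$
\Big\|\int_Je^{is\omega}A^*Mg\,ds\Big\|_{Y^{a}}\lesssim S^{a}\log(2S)\|g\|_{L^2(J)} \tag{3.5}
$$
for $a=0,1$. By Hölder's inequality it also holds for $a=\gamma_1$.

To treat the restriction $s<t$, we decompose as in Christ–Kiselev [CK]. For $t\in J_S$, the set $J_S\cap[0,t]$ consists of a remainder of length at most $1$ and those dyadic subintervals of length at least $1$ whose right sibling contains $t$. For each fixed length these siblings are disjoint. The $X^\gamma$ norm of a sum with disjoint time supports is bounded by a constant times the $\ell^2$ sum of the norms. By Proposition 5 and (3.5), each of the $O(\log 2S)$ lengths thus contributes $O(S^{\gamma_1-\gamma_2}\log 2S)$.

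The remainders obey the same bound, by Minkowski's inequality on each unit interval. For $t$ to the right of $J_S$, use (3.5) with $J=J_S$. Summing over $S$ proves both assertions. ∎

## 4. Structure of the nonlinearity

**Lemma 8.** Solutions of (1.1) satisfy
$$
(\partial_t+i\omega)u=F:=A^*MA\psi+Q+\operatorname{div}r_1+i\omega r_2, \tag{4.1}
$$
where
$$
Q=-\operatorname{div}(\eta\nabla\psi)-\omega^2(\eta\,\omega^2\psi)+\tfrac i2\omega\big((\omega^2\psi)^2-|\nabla\psi|^2\big).
$$
If $j=|\alpha|+10$ and $\|U\|_{W^{j,\infty}}\lesssim1$, then
$$
\|\partial^\alpha(r_1,r_2)\|_{\mathcal H}\lesssim\|U\|_{W^{j,\infty}}^2\sum_{|\beta|\le j}\|\partial^\beta U\|_{\mathcal H}+\|U\|_{W^{j,\infty}}\|\langle x\rangle^{-2}U\|_{H^j}. \tag{4.2}
$$

*Proof.* By (3.1), the mixed difference $[G(\eta,b)-G(0,b)-G(\eta,0)+G(0,0)]\psi$ is minus the divergence of the depth integral of the horizontal part of
$$
\nabla(\phi-\phi^b-\phi^\eta+\phi^0)+p_b\nabla(\phi-\phi^b)+p_\eta\nabla(\phi-\phi^\eta).
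$$
By (3.3), these three terms equal, respectively,
$$
\mathcal R_\eta p_b\mathcal R_bp_\eta\nabla\phi+\mathcal R_\eta p_\eta\mathcal R_0p_b\nabla\phi^b,\qquad p_b\mathcal R_bp_\eta\nabla\phi,\qquad p_\eta\mathcal R_\eta p_b\nabla\phi .
$$
Each product contains $p_\eta$ and the compactly supported factor $p_b$. Apply (3.2) with weight $\langle x\rangle^{-2}$ to the right of $p_b$, and with weight $e^{\kappa\langle x\rangle}$ to its left. This gives the last term of (4.2), since the exponential weight absorbs $\Omega$ and $\langle x/T\rangle^{2/3}$.

For the flat bottom, (3.3) gives
$$\nabla\phi^\eta=\nabla\phi^0+\mathcal R_0p_\eta\nabla\phi^0+\mathcal R_\eta p_\eta\mathcal R_0p_\eta\nabla\phi^0.$$
Insert this in (3.1) and Taylor expand $p_\eta$. The term linear in $\eta$ is the classical one [CS], namely $-\operatorname{div}(\eta\nabla\psi)-\omega^2(\eta\omega^2\psi)$. Each remaining term has at least three factors depending on $U$.

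These expressions are covariant under rotations. So $\Omega$, acting as a Lie derivative, obeys the Leibniz rule, and on $\mathcal R_\eta$ it produces $\mathcal R_\eta(\Omega p_\eta)\mathcal R_\eta$. Put the factor carrying $\Omega$ in weighted $L^2$ and the others in $L^\infty$, using (3.2). This gives the first term of (4.2).

Finally,
$$r_2=\frac{(G(\eta,b)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}-\frac{(\omega^2\psi)^2}2.$$
For $b=0$ this is at least cubic and is estimated in the same way. The difference $[G(\eta,b)-G(\eta,0)]\psi$ comes from the flux $(1+(I+p_\eta)\mathcal R_\eta)p_b\nabla\phi$. It is exponentially localized and bounded by the local norm of $U$, so its contribution to $r_2$ is bounded by the last term of (4.2). ∎

## 5. Energy estimates

In this section $\|U\|_{W^{15,\infty}}$ is small. Let $v=\nabla_{x,y}\phi$ and $q=-\phi_t-\frac12|v|^2$, where time derivatives of $\phi$ are taken at fixed $y$. Let $V$ be the horizontal part of $v$, and put $\mathbf n=(-\nabla\eta,1)$ and $\mathbf n_b=(-\nabla b,1)$. Then
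$$v_t+v\cdot\nabla_{x,y} v+\nabla_{x,y} q=0.$$
On the surface, $q=\eta$ and $\eta_t=v\cdot\mathbf n$. On the bottom, $v\cdot\mathbf n_b=0$. The Taylor coefficient is $a=1-q_y|_{y=\eta}$.

The function $\phi_t$ is harmonic, satisfies the Neumann condition on the bottom, and has the same surface trace as $f_0=-\eta-\frac12|v|^2$. So, on $\Sigma$,
$$
\nabla\phi_t=(1+\mathcal R\Lambda)\nabla f_0=\nabla f_0+\mathcal R_b\big((I+p_b)\nabla f_0+p_\eta\nabla\phi_t\big). \tag{5.1}
$$

**Lemma 9 (propagation of weights).** For every integer $m\ge1$,
$$\|\langle x\rangle^mU(t)\|_{H^{-1}}\lesssim_m\|\langle x\rangle^mU(0)\|_2+t^m\sup_{s\le t}\|U(s)\|_{H^{2m-1}}.$$

*Proof.* The energy density $e=\frac12\eta^2+\frac12\int|v|^2dy$ satisfies $e_t=\operatorname{div}_x\int\phi_tV\,dy$. Let $W=C_m+\langle x\rangle/(1+\langle x\rangle/R)$, with $C_m$ large, and let $E_m^2=\int W^{2m}e\,dx$.

The identity $\psi=\int_{-1}^0(\phi+(1+z)\phi_z)\,dz$ shows that $\|W^mU\|_{H^{-1}}\lesssim E_m$. By (5.1), (3.2) and Poincaré's inequality,
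$$
E_m'\lesssim\|W^{m-1}\phi_t\|_2\lesssim\|W^{m-1}U\|_{H^1}\lesssim E_m^{1-1/m}\|U\|_{H^{2m-1}}^{1/m}.
$$
The last step is Sobolev interpolation on unit squares followed by Hölder's inequality. Integrate in time and let $R\to\infty$. ∎

In particular, $U$ is Schwartz, locally uniformly in time. This justifies the computations below.

Fix $\gamma=0.505$. We make the **bootstrap assumption**
$$
\|u\|_{X^\gamma}\le\varepsilon_1,\qquad \sup_TT^{1/3}\|U\|_{L^2L^\infty}\le\varepsilon_1, \tag{B}
$$
where $\varepsilon\le\varepsilon_1\ll1$. Set $\Theta=\|\nabla U\|_{W^{15,\infty}}+\|U\|_\infty^2+\ell$. Summing over frequencies in (B) gives
$$
\Theta\lesssim\varepsilon_1,\qquad\int_{I_T}\Theta\,dt\lesssim\varepsilon_1,\qquad\int_0^{T_*}\ell\,dt\lesssim\varepsilon_1. \tag{5.2}
$$

**Proposition 10.** Let $\delta>0$, $n\ge20$ and $n_0\ge n+2$. If $\varepsilon_1$ is small in terms of $n,\delta,b$, then
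$$\|U(t)\|_{H^{n-1}}+\|\Omega U(t)\|_{H^{-1}}\lesssim\varepsilon_1\langle t\rangle^\delta.$$

*Proof.* **Step 1: coefficients.** We claim that
$$
\|\nabla_{x,y}v\|_{W^{2,\infty}}+\|\nabla\eta_t\|_{W^{2,\infty}}+\|\nabla_{x,y}q\|_{W^{1,\infty}}+\|(a-1,\nabla a,a_t)\|_\infty\lesssim\Theta. \tag{5.3}
$$
By (3.2) and (3.3), $v-\nabla_{x,z}\phi^0$ is $O(\ell+\|U\|^2_{W^{15,\infty}})$ in $W^{3,\infty}$. The second derivatives of $\phi^0$ are controlled by $\nabla^2\psi$, by translation invariance and $\phi^0_{zz}=-\Delta_x\phi^0$. This bounds the first two terms. The third follows from (5.1).

For $a_t$ we also need $\nabla\phi_{tt}$. The function $\phi_{tt}$ is harmonic with the Neumann condition on the bottom. Its surface trace is
$$-\eta_t-v\cdot(v_t+\eta_tv_y)-\eta_t\phi_{ty}.$$
The gradient of this trace is $-\nabla\eta_t$ plus quadratic terms, so it is $O(\Theta)$ in $W^{2,\infty}$. Now (3.2) proves (5.3). In particular $a\ge\frac12$.

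Near $\Sigma_b$ the geometry is fixed and smooth. Regularity for the Neumann problem, applied to $\phi$ and $\phi_t$, gives
$$
\|v\|_{C^j(\Sigma_b)}+\|\nabla q\|_{C^j(\Sigma_b)}\lesssim_j\ell,\qquad \|v\|_{C^j(\Sigma_b)}\lesssim_j\|v\|_2\qquad\text{for every }j. \tag{5.4}
$$

**Step 2: top-order elliptic bounds.** Put $\mathcal N=\|v\|_{H^n(\Sigma)}+\|\eta\|_{H^n}$. Apply Moser estimates to the last expression in (5.1), absorbing the small multiple of $\|\nabla\phi_t\|_{H^{n-1}}$. Use also $\nabla\psi=(V+v_3\nabla\eta)|_{z=0}$ and the trace theorem. We obtain
$$\|\nabla q\|_{H^{n-1}}+\|\eta_t\|_{H^{n-1}}+\|U\|_{H^{n-1}}\lesssim\mathcal N.$$

The equations $\operatorname{div}v=0$ and $\operatorname{curl}v=0$ express $\partial_zv$ linearly in terms of $\nabla_xv$, with coefficients smooth in $\nabla_{x,z}\rho$. The part of the coefficients involving $\eta$ contributes $O(\varepsilon_1\mathcal N)$ in $H^{n-1}$. Induction on the number of $z$-derivatives gives
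$$
\mathcal N\lesssim\sum_{|\alpha|\le n}\|\partial_x^\alpha v\|_{L^2(\Sigma)}+\|\eta\|_{H^n}. \tag{5.5}
$$

**Step 3: differentiated equations.** We use Alinhac's good unknown, as in [MR]. On $\Sigma$, the Eulerian derivatives are $\partial_3^\rho f=f_y=f_z/\rho_z$ and $\partial_i^\rho f=\partial_if-(\partial_i\rho)f_y$ for $i=t,1,2$. Let $Z=\partial_x^\alpha$ with $1\le|\alpha|\le n$, and set
$$\dot f=Zf-(Z\rho)f_y,\qquad [Z;f,g]=Z(fg)-fZg-gZf.$$
Applying $Z$ to $f_z=\rho_zf_y$ and to the definition of $\partial_i^\rho f$ gives
$$Z\partial^\rho_if=\partial_i^\rho\dot f+(Z\rho)(\partial_i^\rho f)_y+C_i(f),$$
where
$$
C_3(f)=-\rho_z^{-1}[Z;\rho_z,f_y],\qquad C_i(f)=-[Z;\partial_i\rho,f_y]-(\partial_i\rho)C_3(f)\quad(i=t,1,2).
$$
We use the Moser estimate
$$\|[Z;f,g]\|_2\lesssim\|\nabla_xf\|_\infty\|g\|_{H^{n-1}}+\|\nabla_xg\|_\infty\|f\|_{H^{n-1}}.$$
For $f=v,q$, the $\eta$-part of $\rho$ contributes $O(\Theta\mathcal N)$ to these commutators, by Steps 1 and 2. The $b$-part contributes $O(\ell)$, by (5.4). The commutators $[Z;v_i,\partial_i^\rho v]$, and $[Z;V,\nabla\eta]$ on the surface, are also $O(\Theta\mathcal N)$.

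Hence, in Eulerian notation and with errors measured in $L^2$,
$$
\begin{aligned}
(\partial_t+v\cdot\nabla)\dot v+\dot v\cdot\nabla v+\nabla\dot q&=O(\Theta\mathcal N+\ell),\\
\operatorname{div}\dot v&=O(\Theta\mathcal N+\ell),\\
\dot q&=aZ\eta&&\text{on the surface},\\
(\partial_t+V\cdot\nabla)Z\eta-\dot v\cdot\mathbf n-(v_y\cdot\mathbf n)Z\eta&=O(\Theta\mathcal N)&&\text{on the surface}.
\end{aligned}\tag{5.6}
$$
Also $\|\dot q\|_2\lesssim\mathcal N$. On the bottom, $\dot v\cdot\mathbf n_b$ is supported in $\operatorname{supp}b$. There both it and $\dot q$ are $O(\ell)$, by (5.4).

For $Z=\Omega$, put $\dot v=\nabla_{x,y}\Omega\phi$ and $\dot q=\Omega q$, with $\Omega$ acting at fixed $y$. The interior and surface equations are rotation invariant, so (5.6) holds with zero right sides. The statement about the bottom is unchanged.

**Step 4: the energy.** Summing over all the above $Z$, let
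$$\mathcal E=\int|v|^2dxdy+\int\eta^2dx+\sum_Z\Big(\int|\dot v|^2dxdy+\int a(Z\eta)^2dx\Big).$$
The sum of the first two terms is conserved. By (5.4) and (5.5), $\mathcal N^2\lesssim\mathcal E$.

Pair the first equation of (5.6) with $\dot v$ and integrate by parts. By the last equation of (5.6), the surface term $\int aZ\eta\,\dot v\cdot\mathbf n\,dx$ equals
$$\frac12\frac d{dt}\int a(Z\eta)^2dx-\frac12\int(a_t+\operatorname{div}(aV))(Z\eta)^2dx+O(\Theta\mathcal E).$$
The bottom term is $O(\ell^2)$. The term $\int\dot q\operatorname{div}\dot v$ vanishes for $Z=\Omega$, and is otherwise $O((\Theta\mathcal N+\ell)\mathcal N)$. Therefore
$$\mathcal E'\lesssim\Theta\mathcal E+\ell\mathcal E^{1/2}+\ell^2.$$
By (5.2) and Gronwall's inequality, $\mathcal E^{1/2}\lesssim\varepsilon_1\langle t\rangle^{C_n\varepsilon_1}$.

Finally, $\Omega\psi=(\Omega\phi+v_3\Omega\eta)|_{y=\eta}$. The trace identity used in Lemma 9 gives $\|\Omega U\|_{H^{-1}}\lesssim\mathcal E^{1/2}$. ∎

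From now on, $f\lessapprox g$ means $f\le C_{\delta,b}T^{C\delta}g$, where **the constant $C$ in the exponent is absolute**. We choose $\delta$ small, then $m$ large, then $n\gg m$, and set $n_0=n+2$. Put $j_0=K+20$.

**Corollary 11.** For $t\in I_T$ and $|\alpha|\le j_0$,
$$
\|\langle x/T\rangle\Omega^{\le1}\partial^\alpha U\|_2\lessapprox\varepsilon_1,\qquad \|\langle x\rangle^2P_{>T^\delta}U\|_{H^{j_0+2}}\lesssim\varepsilon_1T^{-20}. \tag{5.7}
$$
Also $\|U(t)\|_\infty\lesssim\varepsilon_1T^{-2/9}$. For $|\alpha|\le K+2$,
$$
\|\partial^\alpha(r_1,r_2)\|_{L^1\mathcal H}\lessapprox\varepsilon_1^2T^{-2/3},\qquad \|\partial^\alpha(r_1,r_2)\|_{L^2\mathcal H}\lessapprox\varepsilon_1^2T^{-5/9}. \tag{5.8}
$$

*Proof.* Interpolating Lemma 9 with Proposition 10 gives
$$\|\langle x/T\rangle^{m/2}U\|_{H^{j_0+2}}\lesssim\varepsilon_1T^\delta.$$
Interpolate this with $\|P_{>T^\delta}U\|_{H^{j_0+2}}\lesssim\varepsilon_1T^{-\delta(n-j_0-4)}$ to get the second bound in (5.7).

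For the first bound, the region $|x|\ge T^{1+\delta}$ is negligible when $m$ is large, since $|\Omega f|\le|x||\nabla f|$. In the remaining region the weight is $O(T^\delta)$. There we apply Proposition 10 to frequencies below $T^\delta$, and the second bound to the rest.

The function $t\mapsto\|U(t)\|_\infty$ is $O(\varepsilon_1)$ and has Lipschitz constant $O(\varepsilon_1)$. So, for $t\ge1$, (B) gives
$$\|U(t)\|_\infty^3\lesssim\varepsilon_1\int_{t-1}^t\|U\|_\infty^2\,ds\lesssim\varepsilon_1^3T^{-2/3}.$$
By (5.7), this bound and the bounds on $\|U\|_{L^2L^\infty}$ and $\ell$ in (B) extend to $j_0$ derivatives, with $\lessapprox$. Now (4.2) gives (5.8). ∎

## 6. The cubic nature of the quadratic terms

The expression $Q$ is a finite linear combination of terms $m_0(m_1u^\pm\cdot m_2u^\pm)$. Here $u^+=u$, $u^-=\bar u$, and
$$m_0\in\{\partial_j,\omega,\omega^2\},\qquad m_1,m_2\in\{1,\partial_j\omega^{-1},\omega\}.$$
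On $I_T$, inputs of frequency above $T^\delta$ contribute $O(\varepsilon_1^2T^{-10})$ to every norm below, by (5.7).

We split the remaining inputs into $O(\log 2T)$ pieces $u_N$ with $1/T\le N\lesssim T^\delta$. Here $u_N=P_Nu$, except that $u_{1/T}=P_{\le1/T}u$. The $\mathcal Z$ norm of this lowest piece is understood as $\sum_{N\le1/T}\|P_Nu\|_{\mathcal Z}$, so that $m_1,m_2$ act boundedly on it. Outputs are split in the same way. By (5.7), (B), and Bernstein's inequality for the lowest piece,
$$
\|u_N\|_{L^\infty\mathcal H}\lessapprox\varepsilon_1,\qquad\|u_N\|_{L^2\mathcal Z}\lessapprox\varepsilon_1(NT)^{-1/2}. \tag{6.1}
$$

**Lemma 12 (gain at low frequency).** For $N\lesssim T^\delta$,
$$
\|P_{\le N}F\|_{L^2\mathcal H}\lessapprox\varepsilon_1NT^{-1/2},\qquad \|P_Nu\|_{L^2\mathcal Z}\lessapprox\varepsilon_1N^{3/2}.
$$
If also $N\ge1/T$, then $\|u_N\|_{L^\infty\mathcal H}\lessapprox\varepsilon_1N$.

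*Proof.* Every term of $F$ has an outer factor $\nabla$ or $\omega$. Suppose that, for some $\sigma>0$,
$$
\|P_{\le N}F\|_{L^2\mathcal H}\lesssim\varepsilon_1NT^{\sigma-1/2}\qquad\text{for all }N,T. \tag{6.2}
$$
This holds with $\sigma=2$, by (5.7) and (5.8).

The data satisfy $\|P_{\le N}u(0)\|_{\mathcal H_T}\lesssim\varepsilon N$ for $N\ge1/T$. Also $\|\cdot\|_{\mathcal H_T}\lesssim\|\cdot\|_{\mathcal H_S}$ for $S\le8T$. So Duhamel's formula gives $\|u_N\|_{L^\infty\mathcal H}\lesssim\varepsilon_1NT^\sigma$. Taking the geometric mean with (6.1), we get for $N_1\le N_2$
$$
\|u_{N_1}\|_{L^\infty\mathcal H}\|u_{N_2}\|_{L^2\mathcal Z}\lessapprox\varepsilon_1^2(N_1T^\sigma)^{1/2}(N_2T)^{-1/2}\le\varepsilon_1^2T^{\sigma/2-1/2}.
$$
This bounds the contribution of $Q$ to (6.2). The other terms of $F$ contribute $\lessapprox\varepsilon_1NT^{-1/2}$, by (B) and (5.8).

Thus (6.2) improves from $\sigma$ to $\sigma/2+C\delta$. After finitely many steps it holds with $\sigma=3C\delta$. This proves the first and last bounds.

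For the middle bound, apply Lemma 3 to Duhamel's formula, using $\|\Omega^{\le1}P_Nu(0)\|_2\lesssim\varepsilon N$. ∎

Consequently $\|u_N\|_{L^2\mathcal Z}\lessapprox\varepsilon_1d(N)$, where
$$
d(N)=\min\big(N^{3/2},(NT)^{-1/2}\big)\le\min\big(NT^{-1/8},T^{-3/8}\big). \tag{6.3}
$$

Let $\chi_T(t)$ be a smooth dyadic partition of unity, with $T/2\le1+t\le2T$ on $\operatorname{supp}\chi_T$.

**Proposition 13.** We can write $\chi_TQ=(\partial_t+i\omega)B_T+G_T$, where $B_T,G_T$ are supported in $I_T$, $B_T(0)=0$, and
$$
\|\langle D\rangle^KG_T\|_{L^1\mathcal H}\lessapprox\varepsilon_1^2T^{-21/40},\qquad \|B_T\|_{X^{0.51}}\lessapprox\varepsilon_1^2T^{1/100-1/52}.
$$

*Proof.* For bounded $T$ take $B_T=0$. Assume now that $T$ is large. We suppress factors of $\varepsilon_1$.

It suffices to treat one piece $Q_*(u_1,u_2)$, where $u_i=u_{N_i}$, $N_1\le N_2$, and
$$Q_*(f_1,f_2)=m_0\,(m_1f_1^\pm\cdot m_2f_2^\pm)_{N_0}.$$
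Put $N_*=\min(N_0,N_1)$ and $\mu=N_0N_1N_2$. The two largest frequencies are comparable, so $N_0\lesssim N_2$ and $\mu\approx N_*N_2^2$. By Lemma 12,
$$
\|Q_*(u_1,u_2)\|_{L^2\mathcal H}\lessapprox N_0N_1d(N_2)\le\mu T^{-1/8}. \tag{6.4}
$$
If $\mu\le T^{-9/10}$, the $L^1\mathcal H$ norm is $\lessapprox T^{-21/40}$, and we put this piece in $G_T$. This case includes all pieces with $N_*=1/T$.

Assume now that $\mu>T^{-9/10}$.

**The phase.** Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the lengths of three frequencies summing to zero. By monotonicity and (1.2), every phase $\Phi=\pm\omega(\lambda_1)\pm\omega(\lambda_2)\pm\omega(\lambda_3)$ occurring in $Q_*$ satisfies
$$
|\Phi|\ge\omega(\lambda_2)+\omega(\lambda_3)-\omega(\lambda_2+\lambda_3)=\int_0^{\lambda_2}\!\!\int_0^{\lambda_3}|\omega''(s+s')|\,ds\,ds'\gtrsim\mu T^{-3\delta}. \tag{6.5}
$$

**Time averaging.** Let $\nu=\mu T^{-4\delta}$, so that $1/\nu\le T/8$. Fix $\vartheta\in C_c^\infty(0,1)$ with integral $1$, and put $\tilde\vartheta(s)=\int_s^\infty\vartheta$. Define
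$$
\mathcal Sf(t)=\int_0^\infty\nu\vartheta(\nu s)e^{-is\omega}f(t-s)\,ds,\qquad 
\mathcal If(t)=\int_0^\infty\tilde\vartheta(\nu s)e^{-is\omega}f(t-s)\,ds.
$$
These operators use only times in $[t-1/\nu,t]$. Integration by parts gives
$$(\partial_t+i\omega)\mathcal I=\mathcal I(\partial_t+i\omega)=1-\mathcal S.$$
The operator $\mathcal S$ is bounded on $L^p\mathcal H$, and
$$
\|\mathcal If\|_{L^2\mathcal H}\lessapprox\mu^{-1}\|f\|_{L^2\mathcal H},\qquad 
\|\mathcal If\|_{L^\infty L^2}+N^{-1/2}\|\mathcal IP_Nf\|_{L^2\mathcal Z}\lessapprox\mu^{-1/2}\|f\|_{L^2\mathcal H}. \tag{6.6}
$$
For the last bound, apply Lemma 3 and Minkowski's inequality on intervals of length $1/\nu$, then Cauchy–Schwarz, and sum the squares. The other bounds follow from Young's inequality.

We take
$$B=\mathcal I(\chi_TQ_*(u_1,u_2)),\qquad G=\mathcal S(\chi_TQ_*(u_1,u_2)).$$

**Estimate of $G$.** On $\operatorname{supp}\chi_T$, write $u_i=u_i^{\rm lo}+u_i^{\rm hi}$, where $u_i^{\rm lo}=\mathcal Su_i$ and $u_i^{\rm hi}=\mathcal IP_{N_i}F$. By Lemma 12 and (6.6),
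$$
\|u_i^{\rm hi}\|_{L^2\mathcal H}\lessapprox\mu^{-1}N_iT^{-1/2},\qquad\|u_i^{\rm hi}\|_{L^2\mathcal Z}\lessapprox\mu^{-1/2}N_i^{3/2}T^{-1/2}.
$$
We decompose
$$Q_*(u_1,u_2)=Q_*(u_1^{\rm hi},u_2)+Q_*(u_1,u_2^{\rm hi})-Q_*(u_1^{\rm hi},u_2^{\rm hi})+Q_*(u_1^{\rm lo},u_2^{\rm lo}).$$
By (6.3), the first two terms have $L^1\mathcal H$ norm
$$\lessapprox N_0N_1N_2\,\mu^{-1}T^{-5/8}=T^{-5/8}.$$
The third has norm $\lessapprox N_1^{1/2}\mu^{-1/2}T^{-1}\lessapprox T^{-11/20}$.

For the fourth, let $f_i(s)=e^{is\omega}u_i^{\rm lo}(s)$. This is a time mollification of $e^{is\omega}u_i$, so $\|\partial_s^j\Omega^{\le1}f_i\|_2\lesssim_j\nu^jT^{C\delta}$. Up to a unimodular factor, the Fourier transform of $\mathcal S(\chi_TQ_*(u_1^{\rm lo},u_2^{\rm lo}))(t)$ is
$$
\iint\nu\vartheta(\nu(t-s))\chi_T(s)e^{is\Phi}\,\mathfrak m(\xi,\xi_1)\widehat{f_1^\pm}(s,\xi_1)\widehat{f_2^\pm}(s,\xi-\xi_1)\,d\xi_1\,ds,
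$$
where $\mathfrak m$ is the symbol of $Q_*$. Each integration by parts in $s$ gains $\nu/|\Phi|\lesssim T^{-\delta}$, by (6.5), and there are no boundary terms.

So this term is $O(T^{-j})$ in $L^2$ for every $j$. The same holds after applying $\Omega$, by the Leibniz rule. It is also $\lessapprox1$ in the norm $\|\langle x/T\rangle^{3/4}\Omega^{\le1}\cdot\|_2$, by (5.7). By Hölder's inequality it is $O(T^{-10})$ in $\mathcal H$.

This proves the bound on $G$, since $K$ derivatives cost only $T^{K\delta}$.

**Estimate of $B$.** Use (6.4) with $d(N_2)\le(N_2T)^{-1/2}$, together with (6.6). This gives
$$
\|B\|_{L^\infty L^2}\lessapprox T^{-1/2},\qquad 
\|B\|_{L^2\mathcal Z}\lessapprox N_0N_1^{1/2}N_2^{-1}T^{-1/2}\lesssim N_*^{1/2}T^{-1/2}. \tag{6.7}
$$
We need a second bound when $N_*$ is not small. By the equation, Lemma 12 and Bernstein's inequality, both $u_1$ and $\partial_tu_1$ are $\lessapprox T^{-3/8}$ in $L^2\mathcal Z$. Hence $\|u_1\|_{L^\infty\mathcal Z}\lessapprox T^{-3/8}$, and
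$$\|Q_*(u_1,u_2)\|_{L^2\mathcal Z}\lessapprox T^{-3/4}.$$
The kernel $k_s$ of $e^{-is\omega}P_N$ is radial, and $\|k_s\|_1\lesssim\|k_s\|_2^{1/2}\||x|^2k_s\|_2^{1/2}\lesssim1+|s|N$. Therefore
$$\|B\|_{L^2\mathcal Z}\lessapprox\mu^{-2}T^{-3/4}\lesssim N_*^{-6}T^{-3/4}.$$
The geometric mean of (6.7) and this bound, with weights $\frac{12}{13}$ and $\frac1{13}$, gives
$$\|B\|_{L^2\mathcal Z}\lessapprox T^{-1/2-1/52}.$$
Since $B$ has frequency $N_0\lesssim T^\delta$, this and (6.7) control all three parts of $\|B\|_{X^{0.51}}$. ∎

## 7. Proof of Theorem 1

Assume (B). By (4.1) and Proposition 13, $u$ has the form required in Proposition 7, with
$$
u^\flat=e^{-it\omega}u(0)+\sum_TB_T+\sum_T\int_0^te^{-i(t-s)\omega}\tilde G_T\,ds,\qquad \tilde G_T=G_T+\chi_T(\operatorname{div}r_1+i\omega r_2).
$$
We have $\langle x\rangle^{0.515}\le T^{0.515}\langle x/T\rangle^{2/3}$. So Proposition 13 and (5.8) give
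$$\int\|e^{is\omega}\tilde G_T\|_{Y^{0.515}}\,ds\lessapprox\varepsilon_1^2T^{-1/100}.$$
For small $\delta$, these bounds and those on $B_T$ are summable in $T$. Proposition 5 and Minkowski's inequality yield $\|u^\flat\|_{X^{0.51}}\lesssim\varepsilon+\varepsilon_1^2$. By Proposition 7,
$$\|u\|_{X^\gamma}\le\varepsilon_2:=C(\varepsilon+\varepsilon_1^2).$$

Take $\varepsilon_1=C_1\varepsilon$, with $C_1$ large and then $\varepsilon_0$ small, so that $\varepsilon_2/\varepsilon_1$ is as small as we wish. By Lemma 12,
$$
\|U\|_{L^2L^\infty}\lessapprox\varepsilon_2T^{-1/2}+\sum_{N\le1}\min\big(\varepsilon_1N^{3/2},\varepsilon_2(NT)^{-1/2}\big)\lesssim\varepsilon_1^{1/4}\varepsilon_2^{3/4}T^{-3/8}.
$$
Since $\frac38>\frac13$, both inequalities in (B) hold with $\varepsilon_1/2$ in place of $\varepsilon_1$.

The quantities in (B) are continuous in $T_*$, by Lemma 9, and are $O(\varepsilon)$ at $T_*=0$. So (B) holds on the whole interval of existence. There the depth stays positive and $a\ge\frac12$. Proposition 10 bounds $U$ in $H^{n-1}$ on bounded time intervals, and the second equation of (1.1) then bounds $\|\psi\|_2$. By the continuation criterion, the solution is global.

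The estimates in Theorem 1 follow from (B), (5.2) and Corollary 11. Finally, $\sum_TB_T(t)\to0$ in $H^{20}$, and $\sum_T\int e^{is\omega}\tilde G_T\,ds$ converges absolutely in $H^{20}$. Together with the last assertion of Proposition 7, this proves scattering. ∎
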